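# Shnirelman's inequality in 2D with optimal action: smooth flows and isolated singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every measure-preserving map $f$ of the square is reached, as $t\to1$, by a smooth incompressible flow whose action is arbitrarily close to the infimum over Brenier's generalized flows. This gives Shnirelman's inequality with constant $16$ in $L^2$, and with constant $27$ in every $L^p$, $p<\infty$. If $f$ is smoothly attainable, the same bound holds for a continuous velocity field that reaches $f$ exactly and is smooth outside finitely many points of space-time. This field belongs to $H^s$ for all $s<2$ and has any prescribed non-Osgood modulus of continuity. Both thresholds are sharp. Along the way we extend Shnirelman's approximation theorem for generalized flows to dimension two.

## 1. Introduction

The motion of an incompressible fluid in a vessel $M$ can be recorded by its Eulerian velocity $v$, which is divergence-free and tangent to $\partial M$. It can also be recorded by the Lagrangian flow $\varphi_t$ of $v$, a path in the set $S(M)$ of measure-preserving maps. Arnold [Ar] identified the solutions of the Euler equations with the geodesics of the kinetic energy. This leads to a two-point problem, which we pose for $1\le p<\infty$.

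**Problem 1.1.** Given $f\in S(M)$, how small can the length
$$\operatorname{len}(v)=\int_0^1\|v(t)\|_p\,dt$$
be when the flow of $v$ joins $\mathrm{Id}$ to $f$? How regular can an almost optimal $v$ be?

Brenier's relaxation [Br1] provides a lower bound. A *generalized flow* is a probability measure $\eta$ on absolutely continuous paths $\gamma:[0,1]\to M$ such that $\gamma(t)$ is uniformly distributed for every $t$. Put
$$\mathcal A_p(\eta)=\int\!\!\int_0^1|\dot\gamma|^p\,dt\,d\eta,\qquad \mathsf B_p(f)=\inf\big\{\mathcal A_p(\eta)^{1/p}:\ \gamma(1)=f(\gamma(0))\ \ \eta\text{-a.e.}\big\}.$$
A path of finite length in $S(M)$ induces a generalized flow. After a change of time, it follows that every path from $\mathrm{Id}$ to $f$ has length at least $\mathsf B_p(f)$.

On cubes of dimension at least three, Shnirelman [Sh2] approximated generalized flows by smooth ones with convergence of the action. He also bounded the geodesic distance by a power of $\|f-\mathrm{Id}\|_2$, and Schiffer and Zizza [SZ1] obtained the optimal power $1$.

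### 1.1. The two-point problem on the square

From now on $M=[0,1]^2$. Planar trajectories form braids, and for this reason no such inequality holds for flows that are smooth on the closed time interval [ER, Sh2]. Inequalities with powers smaller than $1$ were proved for permutations of squares in [Sh1, Z]. On the torus, a linear inequality holds in a small $H^s$-neighbourhood of the identity [DHM]. The closest global result is the following.

**Theorem 1.2** (Schiffer–Zizza [SZ2]). *There is $C>0$ with the following property. Let $f$ be an area-preserving diffeomorphism of the open square that extends continuously by the identity to $\partial M$. Then $f$ is reached as $t\to1$ by a flow with velocity $v\in L^1_{\rm loc}([0,1);BV)$ and $\int_0^1\|v\|_2\,dt\le C\|f-\mathrm{Id}\|_2$.*

We improve the bound to the exact infimum, enlarge the class of targets, and determine the possible regularity.

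A *modulus* is a continuous, concave, increasing function $\omega$ on $[0,\infty)$ with $\omega(0)=0$. It is *Osgood* if $\int_0^1dr/\omega(r)=\infty$. We write $C^\omega$ for the functions satisfying $|v(z)-v(z')|\le C\omega(|z-z'|)$. Let $\mathcal D$ be the set of time-one maps of divergence-free fields that are smooth on $[0,1]\times M$ and tangent to $\partial M$.

**Theorem 1.3** (Shnirelman's inequality with optimal action). *Let $1\le p<\infty$, $f\in S(M)$ and $\varepsilon>0$.*

*(a) We have $\|f-\mathrm{Id}\|_p\le\mathsf B_p(f)\le C_p\|f-\mathrm{Id}\|_p$, where $C_2=9\sqrt3<16$ and $C_p<27$ for all $p$.*

*(b) There is a divergence-free $v\in C^\infty([0,1)\times M)$, vanishing near $\partial M$ at each time, such that $\varphi_t\to f$ in $L^p$ as $t\to1$ and*
$$\sup_t\|v(t)\|_p\le\mathsf B_p(f)+\varepsilon.\tag{1.1}$$

*(c) Suppose that $f\in\mathcal D$ and that the modulus $\omega$ is not Osgood. Then (1.1) holds for a continuous divergence-free field $v$ on $[0,1]\times M$, tangent to $\partial M$, with $\varphi_1=f$ a.e. This field is smooth outside a finite subset of $(0,1)\times M^\circ$, and*
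$$v\in L^\infty\big([0,1];\,C^\omega\cap W^{1,r}\cap H^s\big)\qquad\text{for all }r<\infty,\ s<2.\tag{1.2}$$

In (c), almost every trajectory avoids the singular points and is therefore classical and unique. As observed above, $\mathsf B_p(f)$ cannot be replaced in (1.1) by a smaller number.

It is remarked in [SZ2] that one cannot in general require $v\in L^1_tBV_x$ up to the final time. Part (c) shows that no target in $\mathcal D$ is a counterexample. Theorem 1.2 also allows diffeomorphisms that degenerate at the boundary, and these are covered by (b).

The main step is the following result.

**Theorem 1.4** (Approximation of generalized flows in 2D). *Let $\eta$ be a generalized flow with $\mathcal A_p(\eta)<\infty$. There are divergence-free fields in $C_c^\infty((0,1)\times M^\circ)$ whose induced generalized flows $\eta_k$ satisfy $\limsup_k\mathcal A_p(\eta_k)\le\mathcal A_p(\eta)$, and such that the law of $(\gamma(0),\gamma(1))$ under $\eta_k$ converges narrowly to its law under $\eta$. If $p>1$, then in addition $\eta_k\to\eta$ narrowly on $C([0,1];M)$ and $\mathcal A_p(\eta_k)\to\mathcal A_p(\eta)$.*

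Ambrosio and Figalli [AF] asked whether the $L^2$-relaxation of Arnold's distance equals Brenier's distance, and proved equality in dimension at least three. In every dimension they approximated generalized flows by paths of measure-preserving maps, without spatial regularity. Theorem 1.4 shows that there is no gap on the square either.

Finally, the regularity in (1.2) is optimal.

**Proposition 1.5.** *For every $\Lambda>0$ there is $f\in\mathcal D$ with $\|f-\mathrm{Id}\|_\infty\le1/\Lambda$ and the following property. If $v$ is divergence-free, is tangent to $\partial M$, has time-one map $f$, and belongs to $L^1_tC^\omega_x$ for an Osgood modulus $\omega$, then $\int_0^1\|v\|_1\,dt\ge\Lambda$. This applies in particular to fields in $L^1_tH^2_x$ or $L^1_tW^{1,\infty}_x$.*

### 1.2. Plan of the paper

Section 2 describes the method and its sources. Section 3 fixes notation and proves Theorem 1.3(a). Section 4 constructs the flows with isolated singularities. Section 5 proves Theorem 1.4. Section 6 completes the proof of Theorem 1.3 and proves Proposition 1.5. We do not use Theorem 1.2.

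## 2. Crossing streams without additional energy

### 2.1. Strategy of proof

The construction of [SZ2] loses a constant factor where two streams cross. To avoid this loss, we divide the particles of a generalized flow into finitely many colours and follow only their concentrations.

- **Rearrangement.** Permuting the fluid inside cells of side $\ell$ costs $O(\ell)$. Hence the microscopic arrangement of the colours can be changed for free.
- **A rough realization.** A smooth motion of the colours can be realized at the cost of its mean velocity, plus a constant times the cost of the relative velocities.
- **Separation.** Oscillations in space-time make one colour dominate at most points, while the action barely changes. The relative velocities then contribute almost nothing, so the constant in the previous step disappears.
- **The exact endpoint.** One singular point suffices to produce a shear with a jump. Commutators of such shears give permutations of squares, while commutators of smooth shears approximately generate all smooth flows. Comparing the two, we show that a diffeomorphism close to the identity in measure can be reached cheaply.

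### 2.2. Relations with the literature and open problems

The proof of Theorem 1.3(a) is a continuum version of the network argument in [SZ1, SZ2]. From those papers we take the routes, the choice of speed, and the idea of moving part of the fluid at a time while restoring the contents of the pipes.

The multiphase formulation is due to Brenier [Br2], and our thin layers are related to his hydrostatic interpretation of generalized flows [Br3]. The separation step uses localized plane waves in the manner of De Lellis and Székelyhidi [DS]. Sorting squares by adjacent swaps goes back to [Sh1].

Sobolev flows that change topology appear in [ACM]. The Osgood threshold for other questions about incompressible transport is studied in [CK, LLT]. For the approximation of Hamiltonian maps by products of shears, see [BT]. Proposition 1.5 uses the classical winding argument of [Sh2, GL].

We do not treat $p=\infty$, which is included in the general statement of [SZ2]. We also do not determine the best constant in (a). For $p=2$ it is at least $\pi/2$, because $S(M)$ lies on a sphere in $L^2$ on which the identity and the central reflection are antipodal.

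## 3. Preliminaries

### General notation

- The exponent $p\in[1,\infty)$ and a non-Osgood modulus $\omega$ are fixed. If no modulus is prescribed, take $\omega(r)=\sqrt r$.
- We write $z=(x,y)$ and $\nabla^\perp H=(\partial_yH,-\partial_xH)$. Lebesgue measure on $M$ is $\mathrm{Leb}$.
- Maps that agree a.e. are identified. Composition is written $gh$, and $[g,h]=ghg^{-1}h^{-1}$.
- The shears are $X_a(x,y)=(x+a(y),y)$ and $Y_b(x,y)=(x,y+b(x))$.
- $\mathcal R_N$ is the tiling of $M$ by $N^2$ equal squares.
- $\mathcal P$ is the group of maps that permute the tiles of some $\mathcal R_N$ by translations and fix the tiles touching $\partial M$.

### 3.1. Admissible fields

**Definition 3.1.** A divergence-free field is *admissible in* an open set $U\subset\mathbb R^2$ if it is continuous, has compact support in $(0,1)\times U$, is smooth outside a finite set, and satisfies (1.2). If $U$ is not mentioned, then $U=M^\circ$.

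A trajectory that reaches a singular point $(t_0,z_0)$ lies within $C\delta$ of $z_0$ at time $t_0-\delta$. Since the flow preserves area as long as it is smooth, such trajectories start from a null set. The same is true backwards in time. Thus the flow is defined a.e., invertible and area-preserving.

Let $\mathcal G$ be the group of time-one maps of admissible fields, and $\mathcal G_0$ the subgroup obtained from smooth admissible fields. For $g\in\mathcal G$, let $\mathsf L(g)$ be the infimum of $\operatorname{len}(v)$ over admissible fields with time-one map $g$. We use four elementary facts.

**(A1)** Reversal and concatenation give $\mathsf L(g^{-1})=\mathsf L(g)$ and $\mathsf L(gh)\le\mathsf L(g)+\mathsf L(h)$. Moreover, $\|g-\mathrm{Id}\|_p\le\mathsf L(g)$.

**(A2)** A smooth change of time makes $\sup_t\|v(t)\|_p$ arbitrarily close to $\operatorname{len}(v)$.

**(A3)** Mollifying an admissible field in space-time does not increase its length. The mollified fields converge uniformly, so their trajectories converge whenever the limiting trajectory is unique. In particular, their time-one maps converge a.e.

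**(A4)** Push-forward by a smooth diffeomorphism $k$ of the plane with constant Jacobian sends fields admissible in $U$ to fields admissible in $k(U)$. It conjugates the time-one map by $k$. If $k$ preserves area, the length is multiplied by at most $\operatorname{Lip}(k)$.

### 3.2. The inequality for generalized flows

*Proof of Theorem 1.3(a).* The lower bound follows from Jensen's inequality. We prove the upper bound.

*Routes.* Let $R_z$ be the route from $z$ to $f(z)$ that runs first horizontally and then vertically. Its length satisfies $\ell(z)\le\min\{2,\sqrt2\,|f(z)-z|\}$. Define the traffic density $F_s$ by
$$\int_M gF_s=\int_{\{\ell\le s\}}\int_{R_z}g\,d\mathcal H^1\,dz\qquad(g\ge0).$$
If $\ell(z)\le s$, the two legs of $R_z$ lie in $z+[-s,s]e_1$ and $f(z)+[-s,s]e_2$. Since $f$ preserves measure, the right side is at most $4s\int g$. Hence the density exists and $F_s\le4s$.

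Let $F$ be a bounded nonnegative Borel representative of $F_2$. For $p>1$,
$$\int\ell^p=\int_0^\infty(p-1)s^{p-2}\int_M(F-F_s)\,dz\,ds\ge\int_M\int_0^{F/4}(p-1)s^{p-2}(F-4s)\,ds\,dz=\frac1p\int F\Big(\frac F4\Big)^{p-1}.$$
For $p=1$, the first and last expressions are equal.

Traverse $R_z$ with speed $\max\{\ell(z),F/4\}$, where $F$ is evaluated at the current position. This takes a time $T_z\le1$, with $T_z=0$ if $\ell(z)=0$. Call the resulting curve $\Gamma_z(s)$, and extend it by $z$ for $s\le0$ and by $f(z)$ for $s\ge T_z$. Define a measure $\mu$ by
$$\int g\,d\mu=\int_M\int_0^{T_z}g(\Gamma_z(s))\,ds\,dz.$$
The choice of speed gives
$$\mu\le4\,\mathrm{Leb},\qquad E:=\int_M\int_{\mathbb R}|\dot\Gamma_z|^p\,ds\,dz\le\int\ell^p+\int F\Big(\frac F4\Big)^{p-1}\le(1+p)\int\ell^p.\tag{3.1}$$

*Motion along one route.* Write $T=T_z$. We define $\sigma_t(s)$ for $s\in[-4,T]$ and $t\in[0,9]$. For $t\le4$, let $\sigma_t(s)=s+t$. For $\tau\ge0$, let
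$$\sigma_{4+\tau}(s)=\begin{cases}4+s+\min\{T,(\tau+s)_+\},&s<0,\\ 4+s-\min\{4,(\tau-s)_+\},&s>0.\end{cases}$$
For $0<\tau<4+T$, the moving particles of each of the two kinds have density $1/2$ on the same interval,
$$4+\big(\max\{-\tau,\tau-8\},\ \min\{\tau,2T-\tau\}\big).$$
The resting particles fill the remainder of $[0,4+T]$ with density one. For $\tau\ge4+T$ all particles are at rest.

Consequently, $\sigma_t$ sends Lebesgue measure on $[-4,T]$ to Lebesgue measure on $[t'-4,t'+T]$, where $t'=\min\{t,4\}$. Also $|\partial_t\sigma_t|\le1$. At the final time, $\sigma_9(s)\ge T$ for $s<0$ and $\sigma_9(s)=s$ for $s>0$.

*The generalized flow.* Associate to $(s,z)$ the path $t\mapsto\Gamma_z(\sigma_t(s))$. Let $\eta'$ be the image of $\frac14ds\,dz$ on $\{-4<s<0\}$. Let $\eta''$ be the image of $\frac14ds\,dz$ on $\{0<s<T_z\}$, together with constant paths distributed according to $\mathrm{Leb}-\mu/4$.

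Both are probability measures with uniform initial and final laws. The paths of $\eta'$ join $z$ to $f(z)$, and the paths of $\eta''$ are closed. At time $t$, the marginal of $\eta'+\eta''$ is
$$\tfrac14\big((4-t')\,\mathrm{Leb}+\mu+t'f_\#\mathrm{Leb}\big)+\mathrm{Leb}-\tfrac14\mu=2\,\mathrm{Leb}.$$
Moreover, $\int|\dot\gamma(t)|^p\,d(\eta'+\eta'')\le E/4$ for a.e. $t$.

With probability $1/2$, follow $\eta'$ and then $\eta''$, conditioning on the intermediate position. With probability $1/2$, use the opposite order. This is a generalized flow on $[0,18]$ joining $\mathrm{Id}$ to $f$. Rescaling time gives $\mathsf B_p(f)\le18(E/8)^{1/p}$. By (3.1), we may take
$$C_p=18\sqrt2\,\Big(\frac{1+p}8\Big)^{1/p}.$$
Thus $C_2=9\sqrt3$. Since $1+p\le8e^{p/18}$, we also have $C_p\le18\sqrt2\,e^{1/18}<27$. ∎

## 4. Building blocks with isolated singularities

### 4.1. Shears with jumps

Fix a smooth nondecreasing function $\beta$ with $\beta=0$ on $(-\infty,-1]$ and $\beta(y)+\beta(-y)=1$. Put $\theta=\mathbf 1_{(0,\infty)}-\beta$. This function is supported in $[-1,1]$, has integral zero and a unit jump at $0$, and satisfies $|\theta|\le1/2$.

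**Lemma 4.1** (One jump). *Let $I,J$ be compact intervals and let $I+[-|\lambda|,|\lambda|]\subset J^\circ$. There is a field admissible in $J^\circ\times(-3,3)$ whose time-one map equals $X_{\lambda\theta}$ on $I\times\mathbb R$.*

*Proof.* We may assume $0\in I$. Choose a smooth function $\chi$, supported in a compact interval $J_0\subset J^\circ$, that equals one near $I+[-|\lambda|,|\lambda|]$. The odd function $\beta(4y)-\beta(y)$ has a primitive $A$ supported in $[-1,1]$. Let $T$ be the time-one map of $\lambda\nabla^\perp(\chi(x)A(y))$. It is supported in $B=J_0\times[-1,1]$.

Set $\Delta=\operatorname{diag}(1,1/4)$ and $T_n=\Delta^nT\Delta^{-n}$. For $x\in I$ and $y\neq0$, telescoping gives
$$T_{n-1}\cdots T_0(x,y)=\big(x+\lambda(\beta(4^ny)-\beta(y)),\,y\big)\longrightarrow X_{\lambda\theta}(x,y).\tag{4.1}$$

We now perform $T_n$ in a region of diameter $O(2^{-n})$. Multiply the stream function $-(\log2)xy$ by a cutoff that is supported in $J^\circ\times(-3,3)$ and equals one near $J_0\times[-2,2]$. The resulting time-one map $\Phi$ equals $(2\Delta)^{-1}=\operatorname{diag}(1/2,2)$ on $B$.

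For a map $g$, write $g^{[n]}(z)=2^{-n}g(2^nz)$, and put $\Psi_n=\Phi^{[n-1]}\cdots\Phi^{[0]}$. By induction, $\Psi_n=(2\Delta)^{-n}$ on $\Delta^nB$. This set contains the support of $T_n$, so $\Psi_nT_n\Psi_n^{-1}=T^{[n]}$. Therefore
$$\Phi^{[n-1]}T^{[n-1]}\cdots\Phi^{[0]}T^{[0]}=\Psi_nT_{n-1}\cdots T_0.\tag{4.2}$$

During $[1/4,1/2)$, run the flows generating $T^{[0]},\Phi^{[0]},T^{[1]},\Phi^{[1]},\dots$ in this order. During $(1/2,3/4]$, run the inverses of the $\Phi^{[n]}$ in the opposite order. Each step uses a rescaled smooth bump in time. We give the steps of index $n$ durations proportional to
$$\tau_n=(n+1)^{-2}+\frac{2^{-n}}{\omega(2^{-n})}.$$
These are summable because $\omega$ is not Osgood.

During a step of index $n$, the field is supported in $\{|z|\le C2^{-n}\}$ and satisfies $|\nabla^kv|\le C_k2^{(k-1)n}/\tau_n$. Hence $v$ is continuous, and it is smooth away from $(t,z)=(1/2,0)$. During such a step, for $0\le s<2$,
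$$\|\nabla v\|_r\le C(n+1)^22^{-2n/r},\qquad\|v\|_{H^s}\le C(n+1)^22^{-(2-s)n}.$$
By concavity of $\omega$, also
$$|v(z)-v(z')|\le C\min\{2^n|z-z'|,1\}\,\omega(2^{-n})\le C\omega(|z-z'|).$$
Thus $v$ is admissible.

A trajectory that avoids the singular point is at rest during all steps of sufficiently large index. By (4.2), its endpoint is $T_{n-1}\cdots T_0(z)$ for all large $n$. Now apply (4.1). ∎

**Corollary 4.2.** *Let $I\subset J^\circ$ be compact intervals and $d=\operatorname{dist}(I,\partial J)$. Let $a$ be the sum of a smooth function and a step function with finitely many jumps. Suppose that $a$ is supported in $I^\circ$, that $\int a=0$, and that $\|a\|_\infty\le d/6$. Then there is a field admissible in $J^\circ\times I^\circ$, of length at most $C(I,J)\|a\|_\infty$, whose time-one map equals $X_a$ on $I\times\mathbb R$.*

*Proof.* Let $\lambda_j$ be the jumps of $a$, located at $y_j$. For small $\delta$, write
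$$a=a_0+\sum_j\lambda_j\,\theta\big((y-y_j)/\delta\big).$$
Then $a_0$ is smooth and supported in $I^\circ$, has integral zero, and satisfies $\|a_0\|_\infty\le2\|a\|_\infty$.

Push the fields of Lemma 4.1 forward by $(x,y)\mapsto(x,y_j+\delta y)$. Their supports are disjoint, and their total length tends to zero with $\delta$. Run these fields first. Then run $\nabla^\perp(\chi(x)A_0(y))$, where $A_0$ is the compactly supported primitive of $a_0$ and $\chi\in C_c^\infty(J^\circ)$ equals one near $I+[-d/2,d/2]$. This last field is bounded by $C(I,J)\|a\|_\infty$, and it acts as $X_{a_0}$ on the particles that started in $I\times\mathbb R$. ∎

The same statement holds for vertical shears. The cutoffs disappear when we take commutators. Indeed, suppose that $a$ and $b$ are supported in $I$, and that invertible area-preserving maps $g,h$ of the plane satisfy
$$g=X_a\text{ on }I\times\mathbb R,\qquad h=Y_b\text{ on }\mathbb R\times I,\qquad h=\mathrm{Id}\text{ off }I\times\mathbb R.$$
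A conjugate $ghg^{-1}$ depends only on the restriction of $g$ to the support of $h$. Using this twice, we get
$$[g,h]=X_a\,hX_a^{-1}h^{-1}=[X_a,Y_b].\tag{4.3}$$

### 4.2. Swaps and permutations of squares

**Lemma 4.3.** *The map that exchanges two adjacent unit squares by translations, and fixes the rest of the plane, is the time-one map of a field admissible in $\mathbb R^2$.*

*Proof.* Identify the unit grid squares with $\mathbb Z^2$. Let $\Pi$ be the group of finitely supported permutations realized by fields admissible in $\mathbb R^2$. For $a=\mathbf 1_{[0,1)}-\mathbf 1_{[1,2)}$, the shears $X_a$ and $Y_a$ do not commute. By Corollary 4.2 and (4.3), $\Pi$ contains an element $P\ne\mathrm{Id}$.

Choose a translate $P'$ of $P$ whose lexicographically first moved square is the last square moved by $P$. The two supports share exactly one square, so $[P,P']\in\Pi$ is a $3$-cycle.

On a bounded set, any horizontal or vertical shear of $\mathbb Z^2$ agrees with a shear whose profile has compact support and integral zero. By Corollary 4.2, all shears of $\mathbb Z^2$ therefore normalize $\Pi$. They act transitively on ordered triples of distinct squares: first put the squares in different rows, then in columns $1,2,3$, and then in row $0$.

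Hence $\Pi$ contains all $3$-cycles, and so all even permutations. The exchange of two adjacent $2\times2$ blocks is even. Rescaling finishes the proof. ∎

We use the following routing theorem [ACG]: *every permutation of a $k\times k$ array is a product of at most $3k$ rounds, each consisting of disjoint transpositions of adjacent entries.*

**Lemma 4.4.** *Let $Q_1,\dots,Q_m\subset M^\circ$ be closed axis-parallel squares of side $\ell$, with rational vertices and disjoint interiors. If $P\in\mathcal P$ preserves each of them and is the identity elsewhere, then $P\in\mathcal G$ and*
$$\mathsf L(P)\le C\ell\,(m\ell^2)^{1/p}\le C\ell.$$
*In particular, $\mathcal P\subset\mathcal G$.*

*Proof.* Pass to a compatible tiling of mesh $\delta=\ell/k$, and route in all the squares simultaneously. By Lemma 4.3, each swap is realized by a field of size $C\delta$, supported within distance $C\delta$ of the two tiles. For small $\delta$ these supports lie in $M^\circ$.

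Each round splits into a bounded number of families with disjoint supports. A round therefore costs at most $C\delta(mk^2\delta^2)^{1/p}$, and there are at most $3k$ rounds. ∎

**Lemma 4.5.** *If $P_k\in\mathcal P$ and $P_k\to\mathrm{Id}$ in measure, then $\mathsf L(P_k)\to0$.*

*Proof.* Fix integers $K,m\ge2$. The map $P=P_k$ is supported in a rational square $M'\subset M^\circ$ of side at least $1/2$. Divide $M'$ into $K^2$ cells, and each cell into $m^2$ subsquares. Refine the tiling so that it is compatible with these divisions. Choose one subsquare $q_Q$ in each cell $Q$.

For every $\delta>0$, the tiles that leave their cell have total area at most $4K\delta+\|P-\mathrm{Id}\|_1/\delta$. Hence, for large $k$, their area is less than that of one subsquare.

Equally many tiles leave and enter a given cell $Q$. Choose a set $Z_Q\subset q_Q$ consisting of this number of tiles. Let $U$ be a cell-preserving permutation that sends each $Z_Q$ onto the tiles leaving $Q$. Let $V$ be a cell-preserving permutation that sends the tiles entering $Q$ onto $Z_Q$ and equals $(PU)^{-1}$ on all other tiles. Then $P'=VPU$ is supported in $\bigcup_Qq_Q$. By Lemma 4.4, $\mathsf L(U)+\mathsf L(V)\le C/K$.

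Next, a product $R$ of at most $K^2$ transpositions of subsquares gathers the $q_Q$ into a square of side at most $1/m$. Each transposition is a product of at most $4Km$ adjacent ones, and each of those costs at most $C(Km)^{-1-2/p}$ by Lemma 4.4. The same lemma gives $\mathsf L(RP'R^{-1})\le C/m$. Thus
$$\limsup_k\mathsf L(P_k)\le\frac CK+CK^2(Km)^{-2/p}+\frac Cm.$$
Let $m\to\infty$, and then $K\to\infty$. ∎

### 4.3. Diffeomorphisms close to the identity in measure

**Lemma 4.6.** *For every $h\in\mathcal G_0$ we have $\inf_{P\in\mathcal P}\mathsf L(hP^{-1})=0$.*

*Proof.* Let $\mathcal K\subset\mathcal G_0$ be the set of maps with this property. It is closed under composition, by (A4) and the identity
$$h_1h_2(P_1P_2)^{-1}=h_1(h_2P_2^{-1})h_1^{-1}\cdot h_1P_1^{-1}.$$

*Step 1: $\mathcal K$ is $C^1$-closed in $\mathcal G_0$.* It suffices to show that $\mathsf L(h)\to0$ as $h\to\mathrm{Id}$ in $C^1$. Write $h(x,y)=(x',y')$. For $h$ near the identity, $(x',y)$ are global coordinates. The form $(x'-x)\,dy+(y-y')\,dx'$ is closed because $h$ preserves area, and it vanishes near $\partial M$. It therefore equals $dW$ for some $W\in C_c^\infty(M^\circ)$ with small $C^2$ norm. For $0\le t\le1$, the equations
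$$x=x'-t\,\partial_2W(x',y),\qquad y'=y-t\,\partial_1W(x',y)$$
define a compactly supported area-preserving isotopy from $\mathrm{Id}$ to $h$. Its velocity is at most $C\|\nabla W\|_\infty$.

*Step 2: commutators of small shears belong to $\mathcal K$.* Fix compact intervals $I\subset J^\circ$ with $J\subset(0,1)$. Let $a,b\in C_c^\infty(I^\circ)$ have sup norms sufficiently small in terms of $J$. Put $X=X_a$ and $Y=Y_b$. The isotopy $s\mapsto[X_{sa},Y_{sb}]$ is supported near $I\times I$, so $[X,Y]\in\mathcal G_0$. By Step 1, we may assume that $\int a$ and $\int b$ are rational.

Approximate $a$ and $b$ uniformly within $\delta$ by step functions $\bar a$ and $\bar b$ that are supported in $I^\circ$, have the same integrals, and have rational values and jump points. Then $P=[X_{\bar a},Y_{\bar b}]$ belongs to $\mathcal P$.

Apply Corollary 4.2 to $\bar a-a$, and its vertical version to $\bar b-b$. We obtain time-one maps $E$ and $F$ of fields that are supported in $J\times J$ and have length $O(\delta)$. By (4.3), with the notation $E^k=kEk^{-1}$,
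$$P=[XE,YF]=E^X\,(FE^{-1})^{XY}\,(F^{-1})^{XYX^{-1}}\,[X,Y].$$
The three conjugating maps are smooth, do not depend on $\delta$, and send $J\times J$ into $M^\circ$. By (A4), $\mathsf L([X,Y]P^{-1})=O(\delta)$.

*Step 3: conclusion.* Let $H(x,y)=\sum_jb_j(x)a_j(y)$ be a finite sum with $a_j,b_j\in C_c^\infty(0,1)$. Taylor expansion gives
$$K_s:=\prod_j[X_{sa_j},Y_{sb_j}]=\mathrm{Id}+s^2\nabla^\perp H+O(s^3)\qquad\text{in }C^1.$$
Up to an error $O(s^3)$, this is an Euler step of size $s^2$ for the flow of $\nabla^\perp H$ and for its variational equation. Hence $(K_{1/m})^{m^2}$ converges in $C^1$ to the time-one map of $\nabla^\perp H$. By Steps 1 and 2, this map belongs to $\mathcal K$.

Such sums approximate every function in $C_c^\infty(M^\circ)$ in the $C^3$ norm. Thus $\mathcal K$ contains the time-one maps of all autonomous smooth divergence-free fields with compact support in $M^\circ$. Freezing a time-dependent field on short time intervals and applying Step 1 again gives $\mathcal K=\mathcal G_0$. ∎

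**Proposition 4.7.** *If $h_k\in\mathcal G_0$ and $h_k\to\mathrm{Id}$ in measure, then $\mathsf L(h_k)\to0$.*

*Proof.* By Lemma 4.6, choose $P_k\in\mathcal P$ with $\mathsf L(h_kP_k^{-1})\to0$. By (A1), $P_k\to\mathrm{Id}$ in measure. Apply Lemma 4.5. ∎

## 5. Multiphase flows in two dimensions

### 5.1. The cost of moving colours

A *colouring* is a measurable map $c=(c_1,\dots,c_n):M\to[0,1]^n$ with $\sum_ic_i=1$. It is *sharp* if each $c_i$ is an indicator function. The weak-$*$ topology on colourings is metrizable, and the sharp colourings are dense. Define
$$D(c,c')=\inf\Big\{\liminf_k\mathsf L(g_k):\ g_k\in\mathcal G,\ \chi_k\text{ sharp},\ \chi_k\rightharpoonup c,\ \chi_k\circ g_k^{-1}\rightharpoonup c'\Big\}.$$
By a diagonal argument, $D$ is weak-$*$ lower semicontinuous.

**Lemma 5.1.** *Suppose that $D(c,c')<\infty$, and let $\chi_k\rightharpoonup c$ be any sequence of sharp colourings. There are smooth admissible fields $v_k$, with time-one maps $g_k$, such that*
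$$\chi_k\circ g_k^{-1}\rightharpoonup c',\qquad\sup_t\|v_k(t)\|_p\le D(c,c')+o(1).$$
*Consequently, $D$ satisfies the triangle inequality.*

*Proof.* Choose sequences $\chi_k',g_k'$ as in the definition of $D$, with $\mathsf L(g_k')\to D(c,c')$. Fix $K$. Up to an $L^1$ error tending to zero, we may assume that $\chi_k$ and $\chi_k'$ are constant on the tiles of a refinement of $\mathcal R_K$, which may depend on $k$.

In each square of $\mathcal R_K$, the areas of corresponding colours differ by $o(1)$. Inside each such square that does not touch $\partial M$, permute the small tiles so that the colours match as far as possible. By Lemma 4.4, we obtain $P_k\in\mathcal P$ with
$$\mathsf L(P_k)\le C/K,\qquad\|\chi_k\circ P_k^{-1}-\chi_k'\|_1\le C/K+o(1).$$
Let $K$ tend to infinity sufficiently slowly with $k$, and apply (A3) and (A2) to the maps $g_k'P_k$. The triangle inequality follows by applying the first assertion twice in succession. ∎

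### 5.2. Realization by thin layers

**Lemma 5.2.** *Let $r_i\in C_c^\infty(M^\circ)$ satisfy $\sum_ir_i=0$. Suppose that $c_i(t)=c_i(0)-t\,\partial_xr_i$ defines smooth, strictly positive colourings for $0\le t\le1$. Then*
$$D(c(0),c(1))\le2\sup_t\Big(\sum_i\int_M|r_i|^p\,c_i(t)^{1-p}\Big)^{1/p}.$$
*The same holds with $\partial_y$ in place of $\partial_x$.*

*Proof.* Choose a smooth function $\kappa$ that vanishes near $(-\infty,0]$, equals one near $[1,\infty)$, and satisfies $0\le\kappa'\le2$. Divide $M$ into horizontal strips of height $\delta=1/N$.

In the strip $y_0\le y\le y_0+\delta$, evaluate $r_i$ and $c_i$ at $y=y_0$. Put $\zeta=(y-y_0)/\delta$ and $h_i=\sum_{j\le i}c_j$, with $h_0=0$. Define
$$\psi=\delta\sum_ir_i\,\kappa\Big(\frac{\zeta-h_{i-1}}{c_i}\Big),\qquad v=\nabla^\perp\psi.$$
The function $\psi$ vanishes near the boundary of each strip. Thus $v$ is smooth and compactly supported in space.

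Near the interface $\zeta=h_i$ we have $\psi=\delta\sum_{j\le i}r_j$, and hence $v=(0,\delta\,\partial_th_i)$. The flow therefore transports the layers $\{h_{i-1}<\zeta<h_i\}$ exactly. Give the $i$-th layer colour $i$. As $\delta\to0$, these sharp colourings converge weakly to $c(t)$.

The $i$-th layer has thickness $\delta c_i$. On it, $|v_1|\le2|r_i|/c_i$ and $v_2=O(\delta)$. Integrating and letting $\delta\to0$ proves the estimate. ∎

A *smooth multiphase flow* $(c,m)$ consists of smooth functions $c_i>0$ and smooth vector fields $m_i$ on $[0,1]\times M$, with $m_i=0$ near $\partial M$, such that
$$\sum_ic_i=1,\qquad\partial_tc_i+\operatorname{div}m_i=0.$$
Its phase velocities are $u_i=m_i/c_i$. Its mean velocity $v=\sum_im_i$ is divergence-free. Put
$$\mathcal E(c,m)=\int_0^1\!\!\int_M\sum_ic_i|u_i|^p,\qquad\Theta(t)=\Big(\int_M\sum_ic_i|u_i-v|^p\Big)^{1/p}.$$

**Lemma 5.3.** *Every smooth multiphase flow satisfies*
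$$D(c(0),c(1))\le\operatorname{len}(v)+4\int_0^1\Theta(t)\,dt.$$

*Proof.* Consider a short interval $[t_0,t_0+\tau]$, and let $\tilde c(t)$ be $c(t_0)$ transported by $v$. Transporting sharp approximations of $c(t_0)$ shows that
$$D\big(c(t_0),\tilde c(t_0+\tau)\big)\le\int_{t_0}^{t_0+\tau}\|v\|_p\,dt.$$
Set $R_i=\int_{t_0}^{t_0+\tau}(m_i-\tilde c_iv)\,dt$. Then we have the exact identities
$$\sum_iR_i=0,\qquad c_i(t_0+\tau)=\tilde c_i(t_0+\tau)-\operatorname{div}R_i.$$
Uniformly in $t_0$, we also have $R_i=\tau\,[c_i(u_i-v)](t_0)+O(\tau^2)$ and $\nabla R_i=O(\tau)$.

Apply Lemma 5.2 first to the horizontal and then to the vertical components of the $R_i$. All intermediate colourings equal $c(t_0)+O(\tau)$, so they are positive for small $\tau$. We obtain
$$D\big(\tilde c(t_0+\tau),c(t_0+\tau)\big)\le4\tau\,\Theta(t_0)+O(\tau^2).$$
Sum over a uniform partition of $[0,1]$, using the triangle inequality, and let $\tau\to0$. ∎

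### 5.3. Separation of the phases

**Proposition 5.4.** *Every smooth multiphase flow $(c^0,m^0)$ satisfies*
$$D(c^0(0),c^0(1))\le\mathcal E(c^0,m^0)^{1/p}.$$

*Proof.* Fix $\varepsilon>0$. Let $\mathcal F$ be the set of smooth multiphase flows $(c,m)$ with the same initial and final colourings as $c^0$ and with
$$\max_i\|u_i-u_i^0\|_\infty<1,\qquad\mathcal E(c,m)<\mathcal E(c^0,m^0)+\varepsilon.\tag{5.1}$$
Put $\mathcal J(c)=\iint\sum_ic_i^2\le1$. We claim that, for $(c,m)\in\mathcal F$ and $i\ne j$,
$$\sup_{\mathcal F}\mathcal J\ge\mathcal J(c)+\frac18\iint\min\{c_i,c_j\}^2.\tag{5.2}$$

Divide $[0,1]\times M$ into small cubes. In a cube $Q$, let $U$ and $U'$ be the values of $u_i$ and $u_j$ at its centre. Choose a unit vector $\xi\in\mathbb R^2$ orthogonal to $U-U'$. Choose also $a\in C_c^\infty(Q^\circ)$ with
$$0\le a\le\tfrac12\min\{c_i,c_j\},\qquad\int_Qa^2\ge\tfrac18\int_Q\min\{c_i,c_j\}^2.$$
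With $\vartheta=\xi\cdot(z-tU)=\xi\cdot(z-tU')$, define
$$w=\lambda^{-1}a\sin(\lambda\vartheta)\,\xi,\qquad\rho=\operatorname{div}w=a\cos(\lambda\vartheta)+O(\lambda^{-1}).$$
Modify the two phases by
$$\begin{aligned}\hat c_i&=c_i+\rho,&\hat m_i&=m_i+\rho U-(\partial_t+U\cdot\nabla)w,\\ \hat c_j&=c_j-\rho,&\hat m_j&=m_j-\rho U'+(\partial_t+U'\cdot\nabla)w.\end{aligned}$$
The continuity equations, the sum of the concentrations, and the initial and final colourings are preserved exactly. For large $\lambda$, we have $\hat c_i\ge c_i/3$ and $\hat c_j\ge c_j/3$.

Both transport operators annihilate $\vartheta$, so the last terms in $\hat m_i$ and $\hat m_j$ are $O(\lambda^{-1})$. Consequently,
$$|\hat u_i-u_i|=\frac{|\rho(U-u_i)+O(\lambda^{-1})|}{\hat c_i}\le2\operatorname{osc}_Qu_i+O(\lambda^{-1}),$$
and likewise for $j$. Moreover, $\rho\rightharpoonup0$ as $\lambda\to\infty$. If we first take the cubes small and then $\lambda$ large, the velocities and the energy therefore change arbitrarily little. The strict inequalities (5.1) persist. Finally,
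$$\mathcal J(\hat c)-\mathcal J(c)=2\iint\rho\,(c_i-c_j)+2\iint\rho^2\longrightarrow\sum_Q\int_Qa^2.$$
This proves (5.2).

Take a sequence in $\mathcal F$ along which $\mathcal J$ tends to its supremum. By (5.2), $\iint c_ic_j\to0$ for all $i\ne j$. The velocities are uniformly bounded by (5.1), so Jensen's inequality gives
$$\int_0^1\Theta^p\,dt\le\iint\sum_{i\ne j}c_ic_j|u_i-u_j|^p\longrightarrow0.$$
Jensen's inequality also gives $\operatorname{len}(v)\le\mathcal E(c,m)^{1/p}$. Apply Lemma 5.3 along this sequence, and then let $\varepsilon\to0$. ∎

### 5.4. Proof of Theorem 1.4

*Step 1: regularization.* Partition the path space into Borel sets $\Omega_1,\dots,\Omega_n$. With $e_t(\gamma)=\gamma(t)$, let $c_i(t)$ and $m_i(t)$ be the densities of $(e_t)_\#(\mathbf 1_{\Omega_i}\eta)$ and $(e_t)_\#(\dot\gamma(t)\mathbf 1_{\Omega_i}\eta)$. They solve the continuity equations, and $\sum_ic_i=1$. By Jensen's inequality, their energy $\iint\sum_i|m_i|^pc_i^{1-p}$ is at most $\mathcal A_p(\eta)$. We claim that
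$$D(c(0),c(1))\le\mathcal A_p(\eta)^{1/p}.\tag{5.3}$$

Extend $c_i$ by $1/n$ outside $M$, and constantly in time outside $[0,1]$. Extend $m_i$ by zero. The continuity equations then hold in $\mathbb R^3$. Contract space and time by the factor $1-\delta$ about the centre of $[0,1]^3$, and mollify at scale $\delta/4$. Finally, replace $(c_i,m_i)$ by $((1-\delta)c_i+\delta/n,\,(1-\delta)m_i)$.

The result is a smooth multiphase flow. Its energy has not increased, since $(c,m)\mapsto|m|^pc^{1-p}$ is convex. Its initial and final colourings converge in $L^1$ to $c(0)$ and $c(1)$ as $\delta\to0$. Proposition 5.4 and the lower semicontinuity of $D$ give (5.3).

*Step 2: choice of the colours.* Fix $N$. Partition the paths according to the tiles of $\mathcal R_N$ that they occupy at the times $l/N$, $0\le l\le N$. Let $A_l$ be the action of $\eta$ on the $l$-th time interval. After rescaling time, (5.3) gives
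$$D\big(c(\tfrac{l-1}N),c(\tfrac lN)\big)^p\le N^{1-p}A_l.$$
Start with sharp colourings $\chi_k\rightharpoonup c(0)$, and apply Lemma 5.1 successively on the $N$ intervals. We obtain flows $\varphi^k$ of smooth admissible fields, with action at most $\sum_lA_l+o(1)=\mathcal A_p(\eta)+o(1)$, such that
$$\chi_k\circ(\varphi^k_{l/N})^{-1}\rightharpoonup c(l/N)\qquad(0\le l\le N).$$

Each $c_i(l/N)$ is supported in a single tile. Hence, outside a set of area $o(1)$, the particles of colour $i$ visit the tiles prescribed by $\Omega_i$. The area of colour $i$ tends to $\eta(\Omega_i)$.

For large $k$, we thus obtain a smooth flow whose law $\eta_N$ has action at most $\mathcal A_p(\eta)+1/N$ and admits the following coupling with $\eta$. With probability at least $1-1/N$, the two paths lie within $\sqrt2/N$ of each other at all times $l/N$. Letting $N\to\infty$ proves the convergence of the endpoint laws.

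If $p>1$, the oscillation of a path on any interval of length $1/N$ is at most $N^{-1+1/p}\|\dot\gamma\|_{L^p(0,1)}$. The uniform distance between the coupled paths therefore tends to zero in probability, so $\eta_N\to\eta$ narrowly. Lower semicontinuity of $\mathcal A_p$ gives the convergence of the actions. ∎

**Corollary 5.5.** *For $f\in S(M)$ and $\delta>0$, there is a smooth admissible field with $\sup_t\|v(t)\|_p\le\mathsf B_p(f)+\delta$ whose time-one map $g$ satisfies $\|g-f\|_p\le\delta$.*

*Proof.* Apply Theorem 1.4 to an almost optimal generalized flow, and use (A2). The time-one maps satisfy $(\mathrm{Id},g_k)_\#\mathrm{Leb}\to(\mathrm{Id},f)_\#\mathrm{Leb}$. Test this convergence with $(z,z')\mapsto|z'-\tilde f(z)|^p$, where $\tilde f$ is continuous and close to $f$ in $L^p$. It follows that $g_k\to f$ in $L^p$. ∎

## 6. Proof of the main theorem and of its sharpness

*Proof of Theorem 1.3(b).* Fix a small $\delta>0$, and put $\delta_k=\delta^22^{-k}$ and $f_0=f$. Using Corollary 5.5, choose recursively smooth admissible fields $v_k$, with time-one maps $h_k$, such that
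$$\sup_t\|v_k(t)\|_p\le\mathsf B_p(f_k)+\delta_k,\qquad\|f_k-h_k\|_p\le\delta_{k+1},\qquad f_{k+1}:=f_kh_k^{-1}.$$
For $k\ge1$ we have $\|f_k-\mathrm{Id}\|_p\le\delta_k$. Part (a) then gives $\sup_t\|v_k(t)\|_p\le28\delta_k$.

Run $v_0$ during $[0,1-\delta]$. Then run each $v_k$, $k\ge1$, during an interval of length $\delta2^{-k}$. The resulting field is smooth for $t<1$, and
$$\sup_t\|v(t)\|_p\le\max\Big\{\frac{\mathsf B_p(f)+\delta^2}{1-\delta},\ 28\delta\Big\}.$$
This gives (1.1) for small $\delta$. Since $f=f_{k+1}h_k\cdots h_0$, we have $\|f-h_k\cdots h_0\|_p\le\delta_{k+1}$. The path $t\mapsto\varphi_t$ is Lipschitz in $L^p$, so it converges to $f$. ∎

*Proof of Theorem 1.3(c).* Suppose first that $f\in\mathcal G_0$. By Corollary 5.5, there are $g_k\in\mathcal G_0$ with $g_k\to f$ in $L^p$ and $\mathsf L(g_k)\le\mathsf B_p(f)+o(1)$. The maps $fg_k^{-1}\in\mathcal G_0$ tend to the identity in measure. By Proposition 4.7,
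$$\mathsf L(f)\le\limsup_k\big(\mathsf L(fg_k^{-1})+\mathsf L(g_k)\big)\le\mathsf B_p(f).$$
The assertion follows from (A2).

Now let $f\in\mathcal D$ be the endpoint of the flow $f_t$ of $u=\nabla^\perp H$, where $H$ is smooth and vanishes on $\partial M$. Cut off $H$ in a boundary layer of width $\delta$. Since $|H|\le C\delta$ in this layer, we obtain a field $u^\delta$, vanishing near $\partial M$, with $\sup_t\|u^\delta-u\|_p\le C\delta^{1/p}$. Its flow $g_t$ has $g_1\in\mathcal G_0$.

The smooth path $t\mapsto ff_t^{-1}g_t$ joins $f$ to $g_1$. Its velocity is the push-forward of $u^\delta(t)-u(t)$ by $ff_t^{-1}$, so its length is $O(\delta^{1/p})$. In particular, $\mathsf B_p(g_1)\le\mathsf B_p(f)+O(\delta^{1/p})$. Reach $g_1$ by the first part of the proof, and then follow this path backwards to $f$, starting from rest. Taking $\delta$ small and changing time as in (A2) completes the proof. ∎

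*Proof of Proposition 1.5.* By Osgood's uniqueness theorem, the flow of $v$ is an isotopy of homeomorphisms. It preserves area, as one sees by reflecting $v$ across the sides of $M$ and mollifying. It fixes the corners, since a continuous tangent field vanishes there.

For $z\ne z'$, let $W(z,z')$ be the increment of the argument of $\varphi_t(z)-\varphi_t(z')$ over $[0,1]$. For two such isotopies with the same endpoint, the difference of the two functions $W$ is continuous, takes values in $2\pi\mathbb Z$, and vanishes on a pair of corners. The space of distinct pairs is connected, so $W$ depends only on $f$. By area preservation,
$$\iint|W|\,dz\,dz'\le\int_0^1\!\!\iint\frac{|v(t,z)|+|v(t,z')|}{|z-z'|}\,dz\,dz'\,dt\le C\int_0^1\|v(t)\|_1\,dt,$$
where $C$ is an absolute constant.

Take a smooth radial twist, supported in an interior disc of radius $2r$, that rotates the concentric disc of radius $r$ rigidly through $n$ full turns. Its endpoint $f$ satisfies
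$$\|f-\mathrm{Id}\|_\infty\le4r,\qquad\iint|W|\ge2\pi n(\pi r^2)^2.$$
Choose $r$ small and then $n$ large. The last assertion holds because functions in $H^2(M)$ are log-Lipschitz, and the log-Lipschitz modulus is Osgood. ∎

## References

[ACG] N. Alon, F. R. K. Chung, R. L. Graham, *Routing permutations on graphs via matchings*, SIAM J. Discrete Math. 7 (1994).

[ACM] G. Alberti, G. Crippa, A. L. Mazzucato, *Exponential self-similar mixing by incompressible flows*, J. Amer. Math. Soc. 32 (2019).

[AF] L. Ambrosio, A. Figalli, *Geodesics in the space of measure-preserving maps and plans*, Arch. Ration. Mech. Anal. 194 (2009).

[Ar] V. I. Arnold, *Sur la géométrie différentielle des groupes de Lie de dimension infinie et ses applications à l'hydrodynamique des fluides parfaits*, Ann. Inst. Fourier 16 (1966).

[Br1] Y. Brenier, *The least action principle and the related concept of generalized flows for incompressible perfect fluids*, J. Amer. Math. Soc. 2 (1989).

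[Br2] Y. Brenier, *Minimal geodesics on groups of volume-preserving maps and generalized solutions of the Euler equations*, Comm. Pure Appl. Math. 52 (1999).

[Br3] Y. Brenier, *Generalized solutions and hydrostatic approximation of the Euler equations*, Physica D 237 (2008).

[BT] P. Berger, D. Turaev, *Generators of groups of Hamiltonian maps*, preprint (2022).

[CK] R. Colombo, A. Kumar, *Sharpness of the Osgood criterion for the continuity equation with divergence-free vector fields*, arXiv:2601.12096.

[DHM] T. D. Drivas, P. Heslin, G. Misiołek, *Distance geometry and a hydrodynamical Hopf–Rinow criterion*, arXiv:2610.03926.

[DS] C. De Lellis, L. Székelyhidi Jr., *The Euler equations as a differential inclusion*, Ann. of Math. 170 (2009).

[ER] Y. Eliashberg, T. Ratiu, *The diameter of the symplectomorphism group is infinite*, Invent. Math. 103 (1991).

[GL] J.-M. Gambaudo, M. Lagrange, *Topological lower bounds on the distance between area preserving diffeomorphisms*, Bol. Soc. Brasil. Mat. 31 (2000).

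[LLT] K. L. Liss, K. Luan, C. Tan, *Sharpness of the Osgood threshold for anomalous dissipation and non-uniqueness in passive scalar transport*, arXiv:2611.24784.

[Sh1] A. I. Shnirelman, *The geometry of the group of diffeomorphisms and the dynamics of an ideal incompressible fluid*, Mat. Sb. 128 (1985).

[Sh2] A. I. Shnirelman, *Generalized fluid flows, their approximation and applications*, Geom. Funct. Anal. 4 (1994).

[SZ1] S. Schiffer, M. Zizza, *On incompressible flows in discrete networks and Shnirelman's inequality*, arXiv:2410.01576.

[SZ2] S. Schiffer, M. Zizza, *On Shnirelman's inequality in 2D: Irreversible behavior and Euler-Lagrange variational formulation*, arXiv:2609.31294.

[Z] M. Zizza, *An alternative approach to Shnirelman's inequality*, arXiv:2407.09377.
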